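\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ex}{\mathsf{e}}
\newcommand{\per}{\mathsf{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\convdis}{\xrightarrow{\,d\,}}

\title[Random walk bridges on hyperbolic groups]{A branching process approach to random walk bridges on hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider symmetric random walks with finite second moment on non-elementary hyperbolic groups. We prove that the walk conditioned to return to its starting point at time $n$ converges, with distances divided by $\sqrt n$, to the Brownian continuum random tree. This confirms a prediction of Chen and Miermont. We also prove the local limit theorem with exponent $3/2$ for these walks, which Gou\"ezel had obtained for steps with superexponential tails. Both results come from an encoding of closed paths by decorated critical Galton--Watson trees.
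\end{abstract}

\maketitle

\section{Introduction}

A random walk on a non-amenable group is exponentially unlikely to be at its starting point at time $n$. Conditioning on this event yields the \emph{random walk bridge}. Chen and Miermont \cite[Sec.~1.3]{CM} predicted that long bridges in negatively curved spaces such as hyperbolic groups look like the Brownian tree. They described it as a challenge to prove this without the explicit formulas available on regular trees and symmetric spaces.

We prove their prediction for all non-elementary hyperbolic groups. The strategy is the one used by Stufler \cite{St} for level-$k$ phylogenetic networks: write the object as a blow-up of a decorated tree, show that this is a critical Galton--Watson tree, and compare distances along a size-biased spine. A closed path in a hyperbolic group has no evident decomposition of this kind, and there is no formula for the generating series of the pieces. Most of our work goes into constructing a decomposition and proving that it is critical.

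Throughout, $\Gamma$ is a non-elementary hyperbolic group with identity $e$, and $d$ is the word metric of a finite generating set. We write $|x|=d(e,x)$. We fix a symmetric probability measure $\mu$ whose support generates $\Gamma$, and assume that
\begin{equation}\label{eq:moment}
\sum_{x\in\Gamma}\mu(x)|x|^2<\infty .
\end{equation}

\subsection{Asymptotics of transition probabilities}

Let $p_n=\mu^{*n}$, and let $\rho=\lim p_{2n}(e)^{1/2n}$ be the spectral radius. The period $\per$ of the walk is $1$ or $2$.

\begin{theorem}\label{te:llt}
For each $x\in\Gamma$ there is a constant $c(x)>0$ such that
\[
p_n(x)\sim c(x)\rho^n n^{-3/2}
\]
as $n\to\infty$ along the integers with $p_n(x)>0$.
\end{theorem}

For finitely supported $\mu$ this was shown by Lalley \cite{La} on free groups, by Gou\"ezel and Lalley \cite{GL} on cocompact Fuchsian groups, and by Gou\"ezel \cite{Go14} on all hyperbolic groups. The most general earlier version that we know of is \cite[Thm.~1.4]{Go15}, which requires $\sum\mu(x)\exp(K|x|)<\infty$ for every $K$. The proofs in \cite{GL,Go14,Go15} rest on Ancona's inequalities, and these can fail already for exponential tails \cite[Sec.~3]{Go15}. Our proof does not use them. It does use symmetry, and we do not claim that \eqref{eq:moment} is necessary.

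\subsection{Global shape of long bridges}

For $n$ with $p_n(e)>0$, let $(X_0,\dots,X_n)$ be the $\mu$-random walk started at $e$ and conditioned on $X_n=e$. We extend $(i,j)\mapsto d(X_i,X_j)$ to $[0,n]^2$ by bilinear interpolation. Let $\ex$ be the Brownian excursion of duration one, and set
\[
d_{\ex}(u,u')=d_\ex(u',u)=\ex(u)+\ex(u')-2\min_{[u,u']}\ex,\qquad 0\le u\le u'\le 1 .
\]

\begin{theorem}\label{te:height}
There is a constant $\kappa=\kappa(\Gamma,d,\mu)>0$ such that
\[
\Big(\frac{d(X_{un},X_{u'n})}{\kappa\sqrt n}:0\le u,u'\le1\Big)\convdis d_\ex
\]
in $\mathcal C([0,1]^2)$. In particular, $(|X_{un}|/(\kappa\sqrt n):0\le u\le 1)\convdis\ex$.
\end{theorem}

Aldous' Brownian tree $(\mathcal T_\ex,d_\ex,\mu_\ex)$ is the metric space defined by the pseudometric $d_\ex$, equipped with the image of Lebesgue measure \cite{Al,LG}.

\begin{theorem}\label{te:crt}
In the Gromov--Hausdorff--Prokhorov sense,
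\[
\Big(\{X_0,\dots,X_n\},\ \frac{d}{\kappa\sqrt n},\ \frac1n\sum_{i=0}^{n-1}\delta_{X_i}\Big)\convdis(\mathcal T_\ex,d_\ex,\mu_\ex).
\]
\end{theorem}

Bougerol and Jeulin \cite{BJ} proved convergence of the distance from the origin for simple random walk on regular trees and for Brownian motion on rank one symmetric spaces. Convergence of the range is due to Chen and Miermont \cite{CM} in these settings, and independently to Stewart \cite{Ste} on regular trees. To our knowledge, Theorems~\ref{te:height} and~\ref{te:crt} were open on every one-ended hyperbolic group, even for simple random walk.

\subsection{Local shape}

Theorem~\ref{te:llt} also determines the bridge near its starting time.

\begin{corollary}\label{co:local}
For each fixed $j$, the path $(X_0,\dots,X_j)$ converges in total variation to the first $j$ steps of the Markov chain started at $e$ with transition probabilities $\rho^{-1}\mu(x^{-1}y)c(y)/c(x)$.
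\end{corollary}

\subsection*{Notation}

We set $q=\mu/\rho$ and $q_n=p_n/\rho^n$. A \emph{path} $\gamma=(\gamma_0,\dots,\gamma_n)$ is a sequence in $\Gamma$ whose \emph{weight} $q(\gamma)=\prod_i q(\gamma_{i-1}^{-1}\gamma_i)$ is positive. Its length is $\ell(\gamma)=n\ge0$ and its \emph{$s$-weight} is $s^nq(\gamma)$. A \emph{loop} is a closed path. For $A\subset\Gamma$ we let $G^A_s(x,y)$ be the total $s$-weight of the paths in $A$ from $x$ to $y$, and we write $G_s(x)=G_s^\Gamma(e,x)$. Since $\Gamma$ is non-amenable, $G_1$ is finite \cite[Thm.~7.8]{Wo}.

Norms and inner products are those of $\ell^2(\Gamma)$. The operator $Qf=f*q$ is self-adjoint with norm $1$, its spectrum contains $1$, and $G_s=(1-sQ)^{-1}\delta_e$ for $s<1$. We write $S_j=\{x:|x|=j\}$ and $(x|y)=(|x|+|y|-d(x,y))/2$. The letters $c,C$ denote positive constants that may change from line to line. See \cite{GH} for standard facts on hyperbolic groups.

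\section{Encoding loops by decorated trees}\label{sec:encoding}

We will cut a loop wherever it makes a single excursion into a cone. Cones are used in a related way to cut \emph{ballistic} paths into a linear sequence of pieces, in Ornstein--Zernike theory \cite{CI} and on surface groups \cite{HMM}. To obtain a tree of pieces we need cones that are exactly nested, and that occur near every point of $\Gamma$.

\subsection{A nested family of cones}

By \cite[Thm.~6.14]{DGO} there is an element $g$ of infinite order such that the maximal virtually cyclic subgroup $E$ containing $g$ is the direct product of $\langle g\rangle$ and a finite group. Let $\chi:E\to\mathbb Z$ be the homomorphism with $\chi(g)=1$.

For distinct left cosets $X,Y$ of $E$, let $\pi_Y(X)$ be the nearest-point projection of $X$ to $Y$. These projections satisfy the axioms of \cite{BBF}. Bestvina, Bromberg, Fujiwara and Sisto \cite[Thm.~4.1, Lem.~4.13]{BBFS} show that they may be modified as follows. There are a constant $\theta_0$ and a $\Gamma$-equivariant family of non-empty sets $\pi'_Y(X)\subset Y$, of diameter at most $\theta_0$ and within distance $\theta_0$ of $\pi_Y(X)$. Given $X$ and $X'$, only finitely many $Y$ satisfy
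$\operatorname{diam}(\pi'_Y(X)\cup\pi'_Y(X'))>\theta_0$, and each such $Y$ satisfies the exact identity $\pi'_{X'}(X)=\pi'_{X'}(Y)$.

Set $t(y)=\max\chi(\pi'_E(yE))$ for $y\notin E$, and $t(y)=\chi(y)$ for $y\in E$. Write $t_x(y)=t(x^{-1}y)$. For a sufficiently large integer $\theta$ the following hold.
\begin{enumerate}[(T1)]
\item We have $t(hy)=\chi(h)+t(y)$ for $h\in E$, and $t_x$ is constant on each coset other than $xE$.
\item If $xE\ne zE$ and $|t_x(y)-t_x(z)|>\theta$, then $y\notin zE$ and $t_z(y)=t_z(x)$.
\item Given $y,z$, the elements $x$ with $|t_x(y)-t_x(z)|>\theta$ lie in finitely many cosets.
\item Any $y,z$ are joined by a path on which $t$ stays within distance $\theta$ of the interval with endpoints $t(y)$ and $t(z)$.
\item If $t(y)\ge0$ and $t(z)<-2\theta$, then $d(y,z)\ge|y|+|z|-C$.
\item If $y$ tends to the boundary point $g^{\pm\infty}$, then $t(y)\to\pm\infty$.
\end{enumerate}
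Properties (T1)--(T3) restate the cited result; the case $y\in xE$ of (T2) follows from (T1). For (T4)--(T6), note that $t$ differs by a bounded amount from $\chi$ composed with a nearest-point projection to the quasi-geodesic $E$. The projection of a geodesic stays close to the part of $E$ between the projections of its endpoints. If this part is long, the geodesic itself runs close to it. To get a path in (T4), replace each edge of a geodesic by a translate of one of finitely many fixed paths.

We define
\[
H=\{t\ge0\},\qquad H'=\{t\ge-2\theta\},\qquad \cA=\{x\in\Gamma: xH\subset H,\ xH'\subset H'\}.
\]
Then $\cA$ is a monoid. We call the sets $xH$ with $x\in\cA$ \emph{cones}. Note that $x\in xH$.

\begin{lemma}\label{le:cones}
An element $x$ lies in $\cA$ if and only if $x\in H$ and either $x\in E$ or $x^{-1}\notin H'$. Moreover:
\begin{enumerate}[(a)]
\item If $x,y\in\cA$ and $y\in xH$, then $y\in x\cA$.
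\item Any two cones are nested or disjoint.
\item Each $y\in\Gamma$ lies in $xH$ for only finitely many $x\in\cA$.
\item We have $|xy|\ge|x|+|y|-C$ for all $x,y\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in E$ the characterization follows from (T1), so let $x\notin E$. If $x\in\cA$, then $x\in H$ and $xH'$ misses $E\setminus H'$. As $t_x$ is constant on $E$, we get $t(x^{-1})=t_x(e)<-2\theta$. Conversely, let $t(x)\ge0$ and $t_x(e)<-2\theta$. By (T2), every $y\in xH$ satisfies $y\notin E$ and $t(y)=t(x)\ge0$. Again by (T2), every $y\notin H'$ satisfies $t_x(y)=t_x(e)<-2\theta$. Hence $x\in\cA$.

(a) We have $x^{-1}y\in H$, so we may assume $yE\ne xE$ and must show $t_y(x)<-2\theta$. If $x\in E$, then $y\notin E$ and $t_y(x)=t_y(e)$ by (T1). If $x\notin E$, then $|t_x(e)-t_x(y)|>\theta$, so (T2) gives $y\notin E$ and $t_y(x)=t_y(e)$. In both cases $t_y(e)<-2\theta$ because $y\in\cA\setminus E$.

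(b) Let $x,y\in\cA$. If $xE=yE$, the cones are nested by (T1). Otherwise we claim that $t_y(x)<-\theta$ or $t_x(y)<-\theta$. This follows from (T1) if $x$ or $y$ lies in $E$. If neither does and $t_y(x)\ge-\theta$, then $|t_y(e)-t_y(x)|>\theta$, and (T2) yields $t_x(y)=t_x(e)<-2\theta$. So we may assume $t_y(x)<-\theta$. By (T2), $t_x$ is then constant on $yH$. Thus $yH$ is contained in $xH$ or disjoint from it.

(c) By (T3) these $x$ lie in finitely many cosets. In $E$ they satisfy $0\le\chi(x)\le t(y)$. In any other coset $zE$, the element $x=zh$ must satisfy $t_z(e)+2\theta<\chi(h)\le t_z(y)$.

(d) All but finitely many $x\in\cA$ satisfy $t(x^{-1})<-2\theta$. Apply (T5) to $y$ and $x^{-1}$.
\end{proof}

We now fix \emph{base points} $o,o'$ with $t(o),t(o')\ge\theta$. They may coincide. We choose a self-avoiding path $\omega$ from $g^{-3\theta}$ to $o$ and, using (T4), a path $\omega'$ in $H$ from $o'$ to $o$. Let $W$ be the finite set of points of $H$ visited by $\omega$ or $\omega'$.

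By Lemma~\ref{le:cones}, each cone disjoint from $W$ lies in a maximal such cone, and the maximal ones are pairwise disjoint. Write each of them as $zH$ for one chosen $z\in\cA$. Let $Z$ be the set of chosen elements, and let $M\subset\cA$ be the monoid it generates. For words $m,m'$ in the alphabet $Z$ we have
\begin{equation}\label{eq:nest}
\begin{aligned}
&m'H\subset m(H\setminus W)&&\text{if $m$ is a proper prefix of $m'$,}\\
&m'H\cap mH=\emptyset&&\text{if neither is a prefix of the other.}
\end{aligned}
\end{equation}
In particular $M$ is free on $Z$.

\begin{lemma}\label{le:dense}
There is a finite set $F\subset\cA$ such that $xF$ meets $M$ for every $x\in\cA$.
\end{lemma}

\begin{proof}
The set $F_0=\{f\in\cA:fH\cap W\ne\emptyset\}$ is finite by Lemma~\ref{le:cones}(c). If $x\in\cA\setminus F_0$, then $x\in zH$ for some $z\in Z$, and so $x\in z\cA$. We repeat this with $z^{-1}x$. The process stops by Lemma~\ref{le:cones}(c), hence $\cA=MF_0$.

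Choose $j\ge0$ with $g^jF_0^{-1}\subset H$. Given $x\in\cA$, write $xg^j=mf$ with $m\in M$ and $f\in F_0$. Then $m=xg^jf^{-1}\in xH$, so $g^jf^{-1}\in\cA$ by Lemma~\ref{le:cones}(a). Thus we may take $F=g^jF_0^{-1}\cap\cA$.
\end{proof}

\subsection{Confined loops are blow-ups of trees}

Let $\cL$ be the set of loops in $H$ that start at $o$. We say that $m\in M\setminus\{e\}$ is a \emph{cut} of $\gamma\in\cL$ if
\begin{enumerate}
\item $\gamma$ visits $mo$, and stays in $mH$ from its first to its last visit to $mo$;
\item outside of this time window, $\gamma$ does not visit $m(H\setminus W)$.
\end{enumerate}
Translating the part of $\gamma$ in the window by $m^{-1}$ gives a strictly shorter loop in $\cL$, the \emph{inner loop} at $m$. A cut is \emph{minimal} if no proper prefix of it is a cut. By \eqref{eq:nest} the minimal cuts have disjoint windows, and we order them chronologically. A \emph{block} is a loop $b\in\cL$ whose inner loops all have length zero. All cuts of a block are minimal, and we denote their number by $k(b)$.

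A \emph{decorated tree} is a finite plane tree in which each vertex $v$ carries a block $b_v$ such that $k(b_v)$ is the outdegree of $v$. The \emph{position} $m_v\in M$ is defined recursively. The root has position $e$, and the $i$th child of $v$ has position $m_vm$, where $m$ is the $i$th cut of $b_v$.

\begin{lemma}\label{le:encoding}
There is a bijection between $\cL$ and the set of decorated trees such that $q(\gamma)=\prod_vq(b_v)$ and $\ell(\gamma)=\sum_v\ell(b_v)$. The map $v\mapsto m_v$ is a bijection from the non-root vertices to the cuts of $\gamma$.
\end{lemma}

\begin{proof}
Let $m$ be a minimal cut of $\gamma$. We claim that replacing the inner loop at $m$ by any loop from $\cL$ does not change the set of minimal cuts. Clearly $m$ remains a cut. Let $m'\ne e$ be a word that does not have $m$ as a prefix. Whether $m'$ is a cut depends only on the sequence in which $\gamma$ visits the four sets
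\[
\{m'o\},\qquad m'(W\setminus\{o\}),\qquad m'(H\setminus W),\qquad \Gamma\setminus m'H,
\]
with immediate repetitions ignored. By \eqref{eq:nest}, $mH$ lies in one of the last two sets. So the sequence is unchanged, which proves the claim.

Hence erasing the inner loops at the minimal cuts is a bijection from $\cL$ to the set of pairs consisting of a block $b$ and a list of $k(b)$ arbitrary loops from $\cL$. We iterate this on the inner loops. For the last assertion, let $m$ be a cut and $m'\in M\setminus\{e\}$. The set $mm'H$ is visited only in the window of $m$. So $mm'$ is a cut of $\gamma$ if and only if $m'$ is a cut of the inner loop at $m$.
\end{proof}

Set $L(s)=G_s^H(o,o)$ and $\Phi(s,y)=\sum_bq(b)s^{\ell(b)}y^{k(b)}$, the sum ranging over all blocks. The same decomposition applies to paths in $H$ from $o$ to $o'$, with a series $\Psi$ in place of $\Phi$ for the piece at the root. Thus
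\begin{equation}\label{eq:L}
L(s)=\Phi(s,L(s)),\qquad G_s^H(o,o')=\Psi(s,L(s)).
\end{equation}
Appending $\omega'$ to a path does not change its cuts, because $\omega'$ stays in $W$. Hence, coefficient by coefficient,
\begin{equation}\label{eq:Psi}
q(\omega')s^{\ell(\omega')}\Psi(s,y)\le\Phi(s,y).
\end{equation}

\section{Asymptotics of transition probabilities}

In this section we show that the tree of a random loop in $\cL$ is a critical Galton--Watson tree, and deduce Theorem~\ref{te:llt}. We let $s\in[1/2,1)$ and put
\[
r=(1-s)^{-1/2}.
\]
Constants do not depend on $s$. Splitting a path at a marked time gives, for $A\subset\Gamma$,
\begin{equation}\label{eq:deriv}
\frac{d}{ds}\big(sG_s^A(x,y)\big)=\langle G_s^A(x,\cdot),G_s^A(y,\cdot)\rangle .
\end{equation}

\subsection{Preparations}

We use Haagerup's inequality for hyperbolic groups, due to Jolissaint and de la Harpe \cite{Jo,dlH} (see also \cite[Sec.~4]{OR}):
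\begin{equation}\label{eq:RD}
\max(\|f*h\|,\|h*f\|)\le C\|h\|\sum_{j\ge0}(j+1)\|f\one_{S_j}\| .
\end{equation}
Inequalities of this type were used in \cite{CPS} to bound return probabilities from below. The next lemma and its proof are Gou\"ezel's \cite[Sec.~2]{Go14}. We repeat the argument since it needs no assumption on the support.

\begin{lemma}\label{le:sphere}
We have $\|G_1\one_{S_j}\|^2\le C$ for all $j$.
\end{lemma}

\begin{proof}
For any $x,y$ there is an element $a$ of bounded length with $|xay|\ge|x|+|y|$, see \cite[Sec.~2]{Go14}. The general inequality $G_s(x)G_s(y)\le G_s(e)G_s(xy)$ gives $G_s(xay)\ge cG_s(x)G_s(y)$. On $S_j\times S_j$ the map $(x,y)\mapsto xay$ has fibres of bounded size, because $x$ is close to the $j$th point of a geodesic from $e$ to $xay$. Its image lies in boundedly many spheres. So $K_s=\sup_j\|G_s\one_{S_j}\|^2$ satisfies $K_s^2\le CK_s$. As $K_s$ is finite for $s<1$, we get $K_s\le C$. Now let $s\to1$.
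\end{proof}

\begin{lemma}\label{le:norm}
We have $cr\le\|G_s\|^2\le Cr$ and $\sum_x|x|^2G_s(x)^2\le Cr^3$.
\end{lemma}

\begin{proof}
For real $f\in\ell^2(\Gamma)$ and bounded real $\varphi$, the symmetry of $q$ gives the standard localization formula
\begin{equation}\label{eq:IMS}
\langle\varphi f,(1-sQ)\varphi f\rangle=\langle\varphi^2f,(1-sQ)f\rangle+\frac s2\sum_{y,z}q(z)f(y)f(yz)\big(\varphi(y)-\varphi(yz)\big)^2 .
\end{equation}
Take $f=G_s$ and $\varphi=\min(|\cdot|,K)$. The first term on the right vanishes, and the second is at most $C\|G_s\|^2$ by \eqref{eq:moment}. The left side is at least $r^{-2}\|\varphi G_s\|^2$. Letting $K\to\infty$ gives $\sum|x|^2G_s(x)^2\le Cr^2\|G_s\|^2$. So at least half of $\|G_s\|^2$ comes from a ball of radius $Cr$, and Lemma~\ref{le:sphere} yields both upper bounds.

For the lower bound we partition $\Gamma$ as in \cite{Ro}. Let $R=\lceil r\rceil$. Label each $y$ by $j=\lfloor|y|/R\rfloor$ and by the point at distance $\max(j-1,0)R$ from $e$ on a chosen geodesic from $e$ to $y$. A \emph{cell} is the set of points with a given label; it has diameter at most $4R$. If $d(y,y')\le R$, then $(y|y')\ge|y'|-R$. Hence the point in the label of $y'$ is at bounded distance from one of three points on the geodesic to $y$. So a ball of radius $R$ meets at most $C$ cells.

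For each cell $A$ let $\psi_A=\max(0,1-d(\cdot,A)/R)$ and $\varphi_A=\psi_A/(\sum_{A'}\psi_{A'}^2)^{1/2}$. Then
\[
\sum_A\varphi_A^2=1,\qquad \sum_A(\varphi_A(y)-\varphi_A(yz))^2\le C|z|^2r^{-2}.
\]
Choose a unit vector $f\ge0$ with $\langle f,(1-sQ)f\rangle\le2r^{-2}$, and sum \eqref{eq:IMS} over all $\varphi_A$. We find that one of the functions $\varphi_Af$, normalized to a unit vector $h$, satisfies $\langle h,(1-sQ)h\rangle\le Cr^{-2}$. The support of $h$ has diameter at most $6R$. By the Cauchy--Schwarz inequality and \eqref{eq:RD},
\[
cr^2\le\langle h,(1-sQ)^{-1}h\rangle=\langle h,h*(G_s\one_{|\cdot|\le6R})\rangle\le Cr^{3/2}\|G_s\| . \qedhere
\]
\end{proof}

Next we show that long paths are likely to miss small neighbourhoods of suitable boundary points. Fix a visual metric $\bar d$ on $\Gamma\cup\partial\Gamma$. That is, $\bar d(x,y)$ is comparable to $\exp(-\beta(x|y))$ for $x\ne y$, for some $\beta>0$. In particular,
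\begin{equation}\label{eq:visual}
\bar d(y,yz)\le C\exp(-\beta(|y|-|z|)).
\end{equation}

\begin{lemma}\label{le:miss}
For each $\epsilon>0$ there are points $\zeta_1,\dots,\zeta_N\in\partial\Gamma$ and $\alpha>0$ with the following properties. The sets $U_i=\{y\in\Gamma:\bar d(y,\zeta_i)<\alpha\}$ do not contain $e$. If $G_{s,i}(x)$ denotes the $s$-weight of the paths from $e$ to $x$ that visit $U_i$, then for all $s\in[1/2,1)$
\[
\frac1N\sum_{i=1}^N\|G_{s,i}\|\le\epsilon\|G_s\| .
\]
\end{lemma}

\begin{proof}
The group $\Gamma$ contains a quasi-isometrically embedded free group of rank two. So for large $N$ and $\alpha=N^{-C}$ there are $N$ boundary points $\zeta_i$ at $\bar d$-distance at least $4\alpha$ from each other and from $e$. Let $f_i=\min(1,\max(0,2-\bar d(\cdot,\zeta_i)/\alpha))$. These functions are $\alpha^{-1}$-Lipschitz, have disjoint supports in $\Gamma$ and vanish at $e$. Moreover $f_i=1$ on $U_i$. Put
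\[
h_i(y)=\big|(1-sQ)(f_iG_s)(y)\big|\le\sum_zq(z)G_s(yz)|f_i(y)-f_i(yz)| .
\]
The function $w=(1-sQ)^{-1}h_i=h_i*G_s$ satisfies $w\ge f_iG_s$ and $w\ge sQw$. Let $w_j(x)$ be the $s$-weight of the paths from $x$ to $e$ that visit $U_i$ within $j$ steps. Then $w_j=G_s$ on $U_i$, while $w_0=0$ and $w_{j+1}=sQw_j$ outside of $U_i$. By induction $w_j\le w$. Reversing paths, we get $G_{s,i}\le h_i*G_s$.

Set $R_z=|z|+C\log N$ and $\psi_z(j)=\min(1,\exp(-\beta(j-R_z)))$. If the constant in $R_z$ is large enough, \eqref{eq:visual} gives
\[
\sum_i|f_i(y)-f_i(yz)|^2\le2\psi_z(|y|)^2 .
\]
By \eqref{eq:RD} and Minkowski's inequality,
\[
\Big(\sum_i\|G_{s,i}\|^2\Big)^{1/2}\le C\|G_s\|\sum_zq(z)\sum_{j\ge0}(j+1)\psi_z(j)\Big(\sum_{y\in S_j}G_s(yz)^2\Big)^{1/2}.
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{le:sphere}, the sum over $j$ is at most
\[
\Big(\sum_j(j+1)^2\psi_z(j)\Big)^{1/2}\Big(\sum_x\psi_z(|x|-|z|)G_s(x)^2\Big)^{1/2}\le CR_z^{3/2}R_z^{1/2}.
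\]
Now \eqref{eq:moment} gives $\sum_zq(z)R_z^2\le C\log^2N$. Hence the average of $\|G_{s,i}\|$ is at most $CN^{-1/2}(\log N)^2\|G_s\|$, and it remains to take $N$ large.
\end{proof}

Let $U_i'$ be defined like $U_i$, with radius $\alpha/2$. By \eqref{eq:visual}, for each finite set $P\subset\Gamma$,
\begin{equation}\label{eq:gap}
xP\cap U_i'=\emptyset\qquad\text{for all }x\notin U_i\text{ with $|x|$ large enough.}
\end{equation}
By (T6), each of the sets $\Gamma\setminus H$ and $H'$ misses a neighbourhood of a boundary point. There is an element of infinite order with repelling point in this neighbourhood and attracting point arbitrarily close to $\zeta_i$. A high power of it maps the set into $U_i'$. So there are $o_i,\bar o_i\in\Gamma$ with
\begin{equation}\label{eq:oi}
o_i^{-1}(\Gamma\setminus H)\subset U_i',\qquad \bar o_iH'\subset U_i' .
\end{equation}
Replacing $o_i$ by $g^jo_i$ with $j\ge0$ preserves \eqref{eq:oi}. We may therefore assume $t(o_i)\ge\theta$, and also $t(o_ix)\ge\theta$ for any one given $x$.

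\subsection{The tree is critical}

We return to the setting of Section~\ref{sec:encoding}, with arbitrary base points. Constants may depend on them. For $m\in M\setminus\{e\}$, let $V_s(m)$ be the $s$-weight of the loops in $\cL$ that have $m$ as a cut.

\begin{lemma}\label{le:cuts}
We have $\sum_mV_s(m)\ge cr$ for $s$ close to $1$. For large $j$,
\begin{equation}\label{eq:renewal}
cj\le\sum_{|m|\le j}V_1(m)\le Cj .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{le:miss} with $\epsilon=1/4$. Given $s$, choose $i$ with $\|G_{s,i}\|\le\|G_s\|/4$. As there are only $N$ choices, the constants below are uniform in $i$. Let $G^\circ(x)$ be the $s$-weight of the paths from $e$ to $x$ that avoid $U_i\cup xU_i$. Reversing paths shows $G^\circ(x)\ge G_s(x)-G_{s,i}(x)-G_{s,i}(x^{-1})$. Hence $\|G^\circ\|\ge\|G_s\|/2$.

Let $G^\circ(x)>0$, with $|x|$ larger than a suitable constant. Then $x,x^{-1}\notin U_i$. By \eqref{eq:gap}, neither $x\bar o_i$ nor $x^{-1}o_i^{-1}$ lies in $U_i'$. By \eqref{eq:oi}, the element $y=o_ix\bar o_i$ satisfies $y\in H$ and $y^{-1}\notin H'$, so $y\in\cA$. Lemma~\ref{le:dense} provides $f\in F$ with $m=yf\in M$. We build paths from $o$ to $mo$ out of three parts.
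\begin{enumerate}
\item A fixed path in $H$ from $o$ to $o_i$, given by (T4). It avoids $mH$ by Lemma~\ref{le:cones}(c), since $|m|$ is large.
\item The translate $o_i\gamma$ of any path $\gamma$ counted by $G^\circ(x)$. It stays in $H$ by \eqref{eq:oi}. It avoids $mH$ because $mH\subset yH'\subset o_ixU_i$.
\item A path from $o_ix$ to $mo$. As $e\notin U_i$ and $\bar o_ifH'\subset U_i$, the point $m^{-1}o_ix=(\bar o_if)^{-1}$ is not in $H'$. By (T4) it is joined to $g^{-3\theta}$ by a path that avoids $H$ and depends only on $i$ and $f$. We append $\omega$ and translate by $m$. The result lies in $o_ixP$ for a fixed finite set $P$, and hence in $H$ by \eqref{eq:gap} and \eqref{eq:oi}.
\end{enumerate}
The paths so obtained stay in $H$, avoid $m(H\setminus W)$, and visit $mo$ only at their last step. Their total $s$-weight is at least $cG^\circ(x)$. Going out along one of them and back along another gives a loop with cut $m$. Thus $V_s(m)\ge cG^\circ(x)^2$. Each $m$ arises from at most $\#F$ elements $x$. So $\sum_mV_s(m)\ge c\|G^\circ\|^2-C$, and Lemma~\ref{le:norm} gives the first claim.

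Splitting a loop at its first visit to $mo$ shows $V_s(m)\le G_s(o^{-1}mo)^2$, also for $s=1$. Hence Lemma~\ref{le:sphere} gives the upper bound in \eqref{eq:renewal}. Likewise Lemma~\ref{le:norm} gives $\sum_{|m|>Kr}V_s(m)\le Cr/K^2$ for large $K$. Fixing $K$ large and choosing $s$ with $Kr=j$ yields the lower bound, as $V_1\ge V_s$.
\end{proof}

Since $L(1)\le G_1(e)<\infty$, monotone convergence in \eqref{eq:L} gives $\Phi(1,L(1))=L(1)$. So we may define a random block $B$ by
\[
\Prob(B=b)=q(b)L(1)^{k(b)-1}.
\]

\begin{proposition}\label{pro:critical}
The variable $\xi=k(B)$ has mean $1$ and variance $\sigma^2\in(0,\infty)$. Moreover $\lambda=\Ex[\ell(B)]\in(0,\infty)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:encoding}, $V(s)=L(s)+\sum_mV_s(m)$ is the $s$-weight of decorated trees with a marked vertex. The tree of $\gamma$ has at most $\ell(\gamma)+1$ vertices. By Lemma~\ref{le:cuts}, \eqref{eq:deriv} and Lemma~\ref{le:norm}, for $s$ close to $1$
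\[
cr\le V(s)\le(sL(s))'\le\|G_s\|^2\le Cr .
\]
Hence $cr\le L'(s)\le Cr$, and $L(1)-L(s)\ge c/r$. Decomposing at the root gives $V=L+\Phi_yV$ and $L'=\Phi_s+\Phi_yL'$, where the partial derivatives are evaluated at $(s,L(s))$. Therefore
\[
0<1-\Phi_y(s,L(s))=\frac{L}{V}\le\frac Cr,\qquad\Phi_s(s,L(s))=\frac{L'L}{V}\le C .
\]
Letting $s\to1$ gives $\Ex[\xi]=\Phi_y(1,L(1))=1$ and $\lambda=\Phi_s(1,L(1))/L(1)<\infty$. By convexity,
\[
(L(1)-L(s))\,\Phi_{yy}(s,L(s))\le\Phi_y(s,L(1))-\Phi_y(s,L(s))\le C/r .
\]
So $\Phi_{yy}(1,L(1))<\infty$, that is, $\sigma^2<\infty$. The loop of length zero is a block without cuts, so $\sigma^2>0$. Finally $\lambda\ge\Ex[\xi]>0$.
\end{proof}

Let $\tau$ be the decorated Galton--Watson tree in which each vertex receives an independent copy of $B$ and one child for each of its cuts. Let $T$ be its number of vertices, $\boldsymbol\gamma\in\cL$ the corresponding loop, and $\Lambda=\ell(\boldsymbol\gamma)$. Since $\sum_v(k(b_v)-1)=-1$, we have
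\begin{equation}\label{eq:boltzmann}
\Prob(\boldsymbol\gamma=\gamma)=q(\gamma)/L(1),\qquad\gamma\in\cL .
\end{equation}
The function $z=\Ex[s^\Lambda]=L(s)/L(1)$ satisfies $\Ex[z^\xi]-z=\Ex[(1-s^{\ell(B)})z^\xi]$. As $s\to1$, the left side is asymptotic to $\sigma^2(1-z)^2/2$ and the right side to $\lambda(1-s)$. Hence $L(1)-L(s)\sim2a_o/r$ for a constant $a_o>0$. Using the monotonicity of $L'$ and Karamata's Tauberian theorem, we obtain
\begin{equation}\label{eq:confined}
L'(s)\sim a_or,\qquad\sum_{\gamma\in\cL,\ \ell(\gamma)>n}q(\gamma)\sim2a_o(\pi n)^{-1/2}.
\end{equation}
By \eqref{eq:Psi} and Proposition~\ref{pro:critical}, $\Psi_s$ and $\Psi_y$ are finite at $(1,L(1))$. So \eqref{eq:L} shows that
\begin{equation}\label{eq:offdiag}
\lim_{s\to1}r^{-1}\frac d{ds}\big(sG_s^H(o,o')\big)\quad\text{exists and is finite.}
\end{equation}

\subsection{Removing the confinement}

The last step of the following proof, which combines the spectral theorem with a Tauberian theorem, follows \cite{GL}.

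\begin{proof}[Proof of Theorem~\ref{te:llt}]
Fix $x\in\Gamma$ and $\epsilon>0$. Take $U_i$ from Lemma~\ref{le:miss}, and $o_i$ as in \eqref{eq:oi} with $t(o_i),t(o_ix)\ge\theta$. A path that leaves $H_i=o_i^{-1}H$ visits $U_i$. Hence
\[
\|G_s-G_s^{H_i}(e,\cdot)\|\le\|G_{s,i}\|,\qquad\|G_s^\Gamma(x,\cdot)-G_s^{H_i}(x,\cdot)\|\le C_x\|G_{s,i}\| .
\]
For the second bound we prepend a fixed path from $e$ to $x$. So $C_x$ does not depend on $\epsilon$, and $C_e=1$. By \eqref{eq:deriv},
\begin{equation}\label{eq:sandwich}
0\le\frac d{ds}\big(sG_s(x)\big)-\frac1N\sum_{i=1}^N\frac d{ds}\big(sG_s^H(o_i,o_ix)\big)\le(1+C_x)\epsilon\|G_s\|^2 .
\end{equation}
We apply \eqref{eq:offdiag} with base points $o_i$ and $o_ix$. Since $\|G_s\|^2\le Cr$ and $\epsilon$ is arbitrary, the limit
\[
a(x)=\lim_{s\to1}r^{-1}\sum_n(n+1)q_n(x)s^n
\]
exists. Lemma~\ref{le:norm} gives $a(e)>0$, and $q_{n+j}(x)\ge q_n(e)q_j(x)$ then gives $a(x)>0$. For later use, note that \eqref{eq:sandwich} with $x=e$ yields
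\begin{equation}\label{eq:sup}
\sup_oa_o=a(e).
\end{equation}

By the spectral theorem, $q_n(x)=\int u^n\,d\nu_x(u)$ for a signed measure $\nu_x$ on $[-1,1]$. The measures $\nu_e$ and $\nu_e+\nu_x$ are positive, the latter being half the spectral measure of $\delta_e+\delta_x$. Let $\nu$ be one of these two, and let $a$ be $a(e)$ or $a(e)+a(x)$ accordingly. The sequence $I_n=\int_{(0,1]}u^nd\nu$ is non-increasing. Moreover $\sum(n+1)I_ns^n\sim ar$, because $\int_{[-1,0]}(1-su)^{-2}d\nu$ is bounded. Karamata's theorem gives $\sum_{j\le n}(j+1)I_j\sim2a\sqrt{n/\pi}$, and monotonicity then gives $I_n\sim a\pi^{-1/2}n^{-3/2}$. Subtracting the two cases,
\[
\int_{(0,1]}u^n\,d\nu_x\sim a(x)\pi^{-1/2}n^{-3/2}.
\]

If $\per=1$, choose an odd $j$ with $q_j(e)>0$. The operator $Q^j-q_j(e)$ has non-negative entries, so its norm equals the top $1-q_j(e)$ of its spectrum. Hence $-1$ is not in the spectrum of $Q$, and the integral over $[-1,0]$ is exponentially small. If $\per=2$, multiplication by the parity character conjugates $Q$ to $-Q$. So the integrals over $[-1,0)$ and $(0,1]$ agree when $n$ has the parity of $x$. This proves the theorem with $c(x)=\per\,a(x)\pi^{-1/2}$.
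\end{proof}

\section{The global shape of long bridges}

In this section we prove Theorems~\ref{te:height} and~\ref{te:crt}. Lengths of bridges are multiples of $\per$. The \emph{height function} of a loop $\gamma$ of length $\ell\ge1$ is $h_\gamma(u)=\ell^{-1/2}d(\gamma_0,\gamma_{u\ell})$ for $0\le u\le1$, with linear interpolation.

\subsection{Preparations}

We have $\|q_k-q_{k+l}\|^2=q_{2k}(e)-2q_{2k+l}(e)+q_{2k+2l}(e)$. For fixed $\alpha>0$ and $k=\lfloor\alpha n\rfloor$, Theorem~\ref{te:llt} therefore gives
\begin{equation}\label{eq:smooth}
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \max_{0\le l\le\delta n,\ \per\mid l}n^{3/2}\|q_k-q_{k+l}\|^2=0 .
\end{equation}
Also $q_j(x)\le\|q_{\lfloor j/2\rfloor}\|^2\le Cj^{-3/2}$ for all $x$ and $j\ge1$. The increments of the bridge are invariant in law under cyclic shifts, and
\[
\Prob(X_1=z)=q(z)q_{n-1}(z)/q_n(e)\le C\mu(z).
\]
By \eqref{eq:moment}, the largest jump $J=\max_id(X_{i-1},X_i)$ is thus $o_p(\sqrt n)$. Hyperbolicity gives $(X_i|X_j)\ge\min_{i\le l<j}(X_l|X_{l+1})-C\log n$ for $i<j$. Hence
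\begin{equation}\label{eq:treelike}
d(X_i,X_j)\le|X_i|+|X_j|-2\min_{i\le l\le j}|X_l|+2J+C\log n .
\end{equation}

The next proof uses the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}, which was applied to hyperbolic spaces in \cite{NPSS}.

\begin{lemma}\label{le:tight}
For each $\epsilon>0$,
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\Prob\Big(\max_{|i-j|\le\delta n}d(X_i,X_j)>\epsilon\sqrt n\Big)=0 .
\]
\end{lemma}

\begin{proof}
Let $k=\lfloor n/4\rfloor$. Let $\cE$ be the set of sequences $(y_0,\dots,y_{n-2k})$ such that $\big||y_i|-|y_j|\big|>\epsilon\sqrt n$ for some $|i-j|\le\delta n$. By \eqref{eq:treelike} and cyclic invariance, it suffices to prove the claim for the event $(X_k,\dots,X_{n-k})\in\cE$.

We first treat a stationary chain. Let $s=1-1/n$. The transition probabilities
\[
s\,q(y^{-1}y')\frac{G_s(y')}{G_s(y)}+\frac{\one_{y=y'=e}}{G_s(e)}
\]
are reversible with respect to $G_s^2/\|G_s\|^2$. Let $(Y_i)$ be the stationary chain, and let $\Delta_i=|Y_{i+1}|-|Y_i|$. By the Cauchy--Schwarz inequality, $\Prob(Y_0^{-1}Y_1=z)\le q(z)$ for $z\ne e$. So the variables $\Delta_i^2$ are uniformly integrable over all $i$ and $n$, and $\max_{i\le n}|\Delta_i|=o_p(\sqrt n)$.

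Put $D_i=\Delta_i-\Ex[\Delta_i\mid Y_i]$ and $D_i'=-\Delta_{i-1}-\Ex[\Delta_i\mid Y_i]$. These are martingale differences in forward and in backward time, respectively, and their squares are uniformly integrable. Moreover
\[
2(|Y_j|-|Y_i|)=\Delta_i-\Delta_j+\sum_{i<l\le j}(D_l-D_l').
\]
Truncating at level $K$ and recentring splits each of the two martingales into two parts. The first has increments bounded by $2K$, and we apply Azuma's maximal inequality to it on $O(1/\delta)$ time intervals. To the second we apply Doob's inequality. This gives
\[
\limsup_{n\to\infty}\Prob(Y\in\cE)\le C\delta^{-1}\exp\big(-c\epsilon^2/(\delta K^2)\big)+C\epsilon^{-2}\sup_n\Ex[D_0^2;|D_0|>K].
\]
Letting $\delta\to0$ and then $K\to\infty$ shows $\lim_{\delta\to0}\limsup_n\Prob(Y\in\cE)=0$.

We now compare with the bridge. Let $\mathsf K(y,y')$ be the weight of the paths in $\cE$ from $y$ to $y'$. Then $\mathsf K$ has operator norm at most $1$, and
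\[
\Prob((X_k,\dots,X_{n-k})\in\cE)=\frac{\langle q_k,\mathsf Kq_k\rangle}{q_n(e)},\qquad\langle G_s,\mathsf KG_s\rangle\le C\|G_s\|^2\,\Prob(Y\in\cE).
\]
For $0<\delta'<1$, let $f$ be the average of $q_{k+l}$ over the even integers $0\le l\le\delta'n$. Then $f\le CG_s/(\delta'n)$ pointwise, and $\|f\|\le\|q_k\|\le Cn^{-3/4}$. As $\|G_s\|^2\le C\sqrt n$,
\[
\frac{\langle q_k,\mathsf Kq_k\rangle}{q_n(e)}\le\frac{\langle f,\mathsf Kf\rangle+2\|q_k\|\|q_k-f\|}{q_n(e)}\le\frac{C}{\delta'^2}\Prob(Y\in\cE)+Cn^{3/4}\|q_k-f\| .
\]
Let $n\to\infty$, then $\delta\to0$, and finally $\delta'\to0$ using \eqref{eq:smooth}.
\end{proof}

\subsection{The size-biased spine}

Fix a base point $o=o'$, and let $\tau$, $T$, $\boldsymbol\gamma$, $\Lambda$ be as in \eqref{eq:boltzmann}. Since $\Ex[\xi]=1$, we may define independent random elements $\hat m_1,\hat m_2,\dots$ of $M$ by
\[
\Prob(\hat m_i=m)=\Prob(m\text{ is a cut of }B).
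\]
They are the displacements along the spine of the size-biased tree. Induction on $l$ shows that
\begin{equation}\label{eq:manytoone}
\Ex\big[\#\{v\in\tau: v\text{ has depth }l,\ m_v=m\}\big]=\Prob(\hat m_1\cdots\hat m_l=m).
\end{equation}

\begin{lemma}\label{le:stretch}
There is a constant $\eta\in(0,\infty)$ such that $|\hat m_1\cdots\hat m_l|/l\to\eta$ almost surely.
\end{lemma}

\begin{proof}
By \eqref{eq:manytoone}, \eqref{eq:boltzmann} and Lemma~\ref{le:encoding},
\[
\sum_{l\ge1}\Prob(|\hat m_1\cdots\hat m_l|\le j)=L(1)^{-1}\sum_{|m|\le j}V_1(m).
\]
By \eqref{eq:renewal} this sum is of order $j$. Lemma~\ref{le:cones}(d) gives $|\hat m_1\cdots\hat m_l|\ge\sum_{i\le l}(|\hat m_i|-C)$. Suppose that $\Ex|\hat m_1|=\infty$. By truncation and Hoeffding's inequality, $\Prob(|\hat m_1\cdots\hat m_l|\le Kl)$ then decays exponentially in $l$ for each $K$. The sum would be at most $j/K+O_K(1)$ for each $K$, which is impossible.

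So $\Ex|\hat m_1|<\infty$, and Kingman's subadditive ergodic theorem gives a finite constant limit $\eta$. If $\eta=0$, the terms with $l\le Kj$ would contribute $(K+o(1))j$ for each $K$. This is impossible as well.
\end{proof}

\subsection{Heights in random loops}

Let $v_1,\dots,v_T$ be the vertices of $\tau$ in depth-first order, and $B_1,\dots,B_T$ their blocks. Let $\mathsf t_j$ be the time of the first visit of $\boldsymbol\gamma$ to $m_{v_j}o$. We use two classical facts about critical Galton--Watson trees with finite variance \cite{Al}, \cite[Sec.~1]{LG}. First, $\Prob(T>n)\sim cn^{-1/2}$. Second, conditionally on $T=N$ and as $N\to\infty$,
\begin{equation}\label{eq:aldous}
\big(N^{-1/2}\operatorname{depth}(v_{\lceil uN\rceil}):0<u\le1\big)\convdis\frac2\sigma\ex
\end{equation}
with respect to uniform convergence.

\begin{lemma}\label{le:time}
Conditionally on $T=N$, we have $\Lambda=\lambda N+o_p(N)$ and $\max_j|\mathsf t_j-\lambda j|=o_p(N)$.
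\end{lemma}

\begin{proof}
By the cycle lemma, $(B_1,\dots,B_N)$ is a cyclic shift of $N$ independent copies of $B$ conditioned on having $N-1$ cuts in total. By the local limit theorem for sums of copies of $\xi$, the law of any $\lceil N/2\rceil$ of these conditioned copies is at most a constant times the product law. The law of large numbers, applied to both halves, gives
\[
\max_{j\le N}\Big|\sum_{i\le j}\ell(B_i)-\lambda j\Big|=o_p(N).
\]
For the same reason, $\Sigma_K=\sum_i\ell(B_i)\one_{\ell(B_i)>K}$ has conditional mean at most $CN\,\Ex[\ell(B);\ell(B)>K]$.

At time $\mathsf t_j$ the loop has made no step of any $B_i$ with $i\ge j$. It has completed every $B_i$ with $i<j$, except for the blocks of the ancestors of $v_j$. Hence
\[
\Big|\mathsf t_j-\sum_{i<j}\ell(B_i)\Big|\le K\operatorname{depth}(v_j)+\Sigma_K .
\]
The maximal depth is $O_p(\sqrt N)$ by \eqref{eq:aldous}. As $\lambda<\infty$ and $K$ is arbitrary, the lemma follows.
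\end{proof}

\begin{lemma}\label{le:window}
Let $\kappa_o=2\eta/(\sigma\sqrt\lambda)$ and fix $\delta>0$. Conditionally on $n<\Lambda\le(1+\delta)n$, we have $h_{\boldsymbol\gamma}\convdis\kappa_o\ex$ in $\mathcal C([0,1])$.
\end{lemma}

\begin{proof}
Call this event $A_n$. By \eqref{eq:confined} its probability is of order $n^{-1/2}$. By \eqref{eq:boltzmann} and Theorem~\ref{te:llt}, the law of $o^{-1}\boldsymbol\gamma$ given $A_n$ is therefore at most a constant times a mixture of laws of bridges of length greater than $n$. So Lemma~\ref{le:tight} shows that $h_{\boldsymbol\gamma}$ is tight given $A_n$.

Let $A_n'=\{n<\lambda T\le(1+\delta)n\}$. In the depth-first exploration $T$ is a stopping time, so Wald's identity gives
\[
\Prob(\Lambda>n,\ T\le\epsilon n)\le\lambda\,\Ex[\min(T,\epsilon n)]/n\le C\sqrt{\epsilon/n}.
\]
By Lemma~\ref{le:time}, $\Prob(T>\epsilon n,\ |\Lambda/T-\lambda|>\epsilon)=o(n^{-1/2})$ for each $\epsilon>0$. Together with $\Prob(T>n)\sim cn^{-1/2}$, this shows that the symmetric difference of $A_n$ and $A_n'$ has probability $o(n^{-1/2})$. We may thus condition on $A_n'$ instead.

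Fix $K,\epsilon>0$. Call a vertex $v$ \emph{bad} if its depth $l$ is at most $K\sqrt n$ and $\big||m_v|-\eta l\big|>\epsilon\sqrt n$. By \eqref{eq:manytoone} and Lemma~\ref{le:stretch}, the expected number of bad vertices is $o(\sqrt n)$. Given $A_n'$ it is therefore $o(n)$. By \eqref{eq:aldous}, given $A_n'$ there is no vertex deeper than $K\sqrt n$, except with a probability that is small for large $K$.

At time $\mathsf t_j$ the loop is at distance $|m_{v_j}|+O(1)$ from $o$. By Lemma~\ref{le:time}, $\mathsf t_j/\Lambda=j/T+o_p(1)$ uniformly in $j$. Using the tightness of $h_{\boldsymbol\gamma}$, we conclude that given $A_n'$
\[
\int_0^1\min\Big(1,\Big|h_{\boldsymbol\gamma}(u)-\frac{\eta}{\sqrt{\lambda T}}\operatorname{depth}(v_{\lceil uT\rceil})\Big|\Big)\,du\to0
\]
in probability. By \eqref{eq:aldous}, every subsequential limit of $h_{\boldsymbol\gamma}$ is distributed like $\kappa_o\ex$.
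\end{proof}

It remains to remove the confinement to $H$ and the averaging over lengths.

\begin{proof}[Proof of Theorem~\ref{te:height}]
Let $P_n$ be the law of the height function of the bridge of length $n$. Let $P_{n,\delta}$ be the mixture of the laws $P_j$ with $n<j\le(1+\delta)n$, with weights proportional to $q_j(e)$. These laws are tight by Lemma~\ref{le:tight}.

By Theorem~\ref{te:llt}, $\sum_{j>n}q_j(e)\sim2a(e)(\pi n)^{-1/2}$. Comparing with \eqref{eq:confined}, a loop drawn from the corresponding mixture of bridges stays in $o^{-1}H$ with probability tending to $a_o/a(e)$. By Lemma~\ref{le:window}, every subsequential limit of $P_{n,\delta}$ is at least $a_o/a(e)$ times the law of $\kappa_o\ex$. Distinct multiples of $\ex$ have distinct quadratic variations, so their laws are mutually singular. Hence $\kappa_o$ has the same value $\kappa$ for all $o$ with $a_o>a(e)/2$. By \eqref{eq:sup}, $P_{n,\delta}$ converges to the law of $\kappa\ex$ for each $\delta>0$.

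Next let $0<\delta\le\alpha<1/4$, $k=\lfloor\alpha n\rfloor$ and $n<j\le(1+\delta)n$. Restrict the bridges of lengths $n$ and $j$ to the times $k,\dots,n-k$. The restrictions assign to a path $\gamma$ from $y$ to $y'$ probabilities proportional to
\[
q_k(y)q(\gamma)q_k(y')\qquad\text{and}\qquad q_k(y)q(\gamma)q_{k+j-n}(y').
\]
These two measures have mass of order $n^{-3/2}$. As $\|Q\|=1$, their $\ell^1$-distance is at most $\|q_k\|\|q_k-q_{k+j-n}\|$. By \eqref{eq:smooth} we can couple the restrictions so that, uniformly in $j$, they agree with a probability that tends to $1$ as $n\to\infty$ and then $\delta\to0$. If they agree, the height functions differ by at most the sum of their moduli of continuity at $3\alpha$, plus $\delta$ times the larger of their maxima. Since $\alpha$ is arbitrary, tightness implies that the Prokhorov distance between $P_n$ and $P_{n,\delta}$ tends to $0$ as $n\to\infty$ and then $\delta\to0$. Thus $P_n$ converges to the law of $\kappa\ex$.

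We finish with the re-rooting argument of Chen and Miermont \cite[Sec.~4]{CM}. The rescaled distance functions are tight by Lemma~\ref{le:tight}. Let $D$ be a subsequential limit. We have just shown that $\ex=D(0,\cdot)$ is a Brownian excursion, and \eqref{eq:treelike} gives $D\le d_\ex$. Let $u\le u'$. By cyclic invariance, $D(u,u')$ has the law of $\ex(u'-u)$. So does $d_\ex(u,u')$, by the re-rooting invariance of the Brownian tree \cite[Prop.~4.9]{MM}. Hence $D(u,u')=d_\ex(u,u')$ almost surely, and $D=d_\ex$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:crt}]
By Skorokhod's theorem we may assume that the convergence in Theorem~\ref{te:height} is almost sure. For $u\in[0,1]$, match $X_{\lfloor un\rfloor}$ with the image of $u$ in $\mathcal T_\ex$. This is a correspondence whose distortion tends to zero. Choosing $u$ uniformly gives a coupling of the two measures that is supported on it. This implies Gromov--Hausdorff--Prokhorov convergence \cite[Sec.~6]{Mi}.
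\end{proof}

\section{The local shape of long bridges}

\begin{proof}[Proof of Corollary~\ref{co:local}]
Let $\gamma$ be a path of length $j$ from $e$ to $x$. By Theorem~\ref{te:llt},
\[
\Prob((X_0,\dots,X_j)=\gamma)=q(\gamma)\frac{q_{n-j}(x)}{q_n(e)}\to q(\gamma)\frac{c(x)}{c(e)} .
\]
The ratio is bounded uniformly in $x$ and in large $n$, and the weights $q(\gamma)$ sum to $\rho^{-j}$. By dominated convergence the limit is a probability measure, and the convergence holds in total variation. It is the law of the first $j$ steps of the stated chain.
\end{proof}

\end{document}
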